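\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\p{\partial}
\def\e{\epsilon}
\def\T{\mathcal T}
\def\N{\mathcal N}
\def\Rs{\mathcal R}
\def\Lin{\mathcal L}
\def\bu{\mathbf u}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title{Sharp Convergence to the Blasius Profile\\ in the Steady Navier--Stokes Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Serrin showed that the Blasius profile attracts solutions of the steady Prandtl equation, and Jia, Lei and Yuan found the optimal rate $x^{-1}$. We study the same problem for the steady Navier--Stokes equations past a semi-infinite plate, at fixed viscosity. We consider any bounded symmetric flow that tends to the uniform stream and whose horizontal velocity stays above some positive multiple of the Blasius profile. No smallness is assumed.

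We prove that every such flow converges to the Blasius profile, and we find the exact rates with their constants. Inside the layer the rate is $x^{-1}\log x$, in mean square over dyadic intervals, so the Prandtl rate is never attained. This justifies the logarithmic skin friction law of Goldstein and Imai, and Imai's formula for the drag. We also construct flows in this class outside a bounded neighborhood of the leading edge.
\end{abstract}

\tableofcontents

\section{Introduction}
We consider steady viscous flow past the plate $\{x\geq0,\ y=0\}$, symmetric about the $x$-axis. Its stream function $\psi$ solves
\begin{equation}\label{NS}
\begin{cases}
u\Omega_x+v\Omega_y=\Delta\Omega,\quad \bu=[u,v]=[\psi_y,-\psi_x],\quad\Omega=\Delta\psi,& y>0;\\
\psi=\psi_y=0,& y=0,\ x>0;\\
\psi=\Omega=0,& y=0,\ x<0.
\end{cases}
\end{equation}
The oncoming stream is $[1,0]$. We write $r=\sqrt{x^2+y^2}$, and $\tau(x)=u_y(x,0)$ for the skin friction.

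\subsection{Physical Background}
This is the problem for which Blasius \cite{Bl} computed his profile. The plate has no length, so the viscosity can be scaled to one and \eqref{NS} contains no parameter. The coordinate $x$ is itself the local Reynolds number. Near the leading edge the flow is not a boundary layer. Boundary layer theory predicts that it becomes one as $x\to\infty$.

\subsection{The Blasius Profile and Attached Flows}
Let $f$ solve $f'''+\frac12ff''=0$ with $f(0)=f'(0)=0$ and $f'(\infty)=1$. It is classical that $0<f''(t)\lesssim e^{-ct^2}$. Set
\[
t=\frac y{\sqrt x},\qquad\bar\psi=\sqrt xf(t),\qquad\bar u=f'(t),\qquad\lambda=f''(0),\qquad\beta=\lim_{t\to\infty}\big(t-f(t)\big).
\]
The function $tf'-f$ increases from $0$ to $\beta$.

\begin{definition}\label{def}
An \emph{attached flow} is a smooth solution of \eqref{NS} in $\{y\geq0,\ r\geq R\}$, for some $R$, such that:
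\begin{itemize}
\item[(1)] $\bu$ is bounded, and $\bu\to[1,0]$ as $r\to\infty$, uniformly in $\{y\geq\mu x\}$ for each $\mu>0$;
\item[(2)] for some $c_0>0$, we have $u\geq c_0\bar u$ whenever $x\geq R$ and $0\leq y\leq x$.
\end{itemize}
\end{definition}

The constant $c_0$ can be arbitrarily small, and no bound on derivatives of $\bu$ is assumed. Nothing is required for $r<R$, where there may be a force or a nose of any shape.

\begin{question}\label{Q}
Does every attached Navier--Stokes flow converge to the Blasius profile? If so, is the rate the one given by the Prandtl equation?
\end{question}

\subsection{Results in Existing Literature}
For the Prandtl equation, convergence is due to Serrin \cite{Se}, and rates to Iyer \cite{Iy} and Wang and Zhang \cite{WZ}. Jia, Lei and Yuan \cite{JLY} proved the optimal bound $\|u-\bar u\|_{L^\infty_y}\lesssim x^{-1}$, which is attained by a shift of the origin of $x$. See Gao and Zhao \cite{GZh} for a refinement.

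For the steady Navier--Stokes equations, boundary layer expansions at a motionless wall were justified by G\'erard-Varet and Maekawa \cite{GM}, Guo and Iyer \cite{GI}, and Gao and Zhang \cite{GZ}. The work closest to ours is that of Iyer and Masmoudi \cite{IM}, who proved stability of the Blasius layer globally in $x$. These results are perturbative: the viscosity is small, and the solution is built near a prescribed expansion. They do not apply to a flow that has passed through a region of moderate Reynolds number.

Formal answers to Question \ref{Q} are much older. Goldstein \cite{Go} and Imai \cite{Im} found that the expansion of the skin friction must contain a term $x^{-3/2}\log x$, and Imai computed the constant term of the drag. See \cite[Chapter 7]{VD} for an account and \cite{VV} for a numerical solution. To our knowledge neither prediction has been proved.\\

{\bf Heuristic Analysis.} {\small In the von Mises variables $(x,\psi)$, the Prandtl equation is $u_x=(u^2/2)_{\psi\psi}$. It conserves the moment $\int\psi(u-\bar u)\,d\psi$, which equals $s/2$ for the shifted profile $\bar u(x-s,\cdot)$. The Navier--Stokes corrections have relative size $1/x$. They make this moment grow like $\log x$, so the virtual origin of the layer drifts logarithmically.}

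\subsection{Main Results}
Let $f_1(t)=\int_0^tf$, and define
\begin{equation}\label{gamma}
\gamma=\frac12\int_0^\infty tf''(tf'-f)f_1\,dt>0.
\end{equation}

\begin{theorem}\label{main}
Every attached flow converges to the Blasius profile. For each $\sigma>0$, as $x\to\infty$,
\begin{equation}\label{outer}
\|u-\bar u\|_{L^\infty_y}=\frac{\beta}{4\sqrt2}\,x^{-1/2}+O(x^{-3/4+\sigma}).
\end{equation}
Moreover, for $0\leq y\leq x$,
\begin{equation}\label{inner}
u=\bar u+\frac{\gamma\log x}{2x}\,tf''(t)+\frac{1+t}{x}E_1,\qquad
\tau=\frac\lambda{\sqrt x}\Big(1+\frac{\gamma\log x}{2x}+\frac{E_2}x\Big),
\end{equation}
where, uniformly for large $L$,
\[
\frac1L\int_L^{2L}\Big(\sup_{0\leq y\leq x}|E_1(x,y)|^2+|E_2(x)|^2\Big)dx\lesssim1.
\]
\end{theorem}

\begin{remark}
The leading term of \eqref{outer} is reached at $y\sim x$ and comes from the displaced outer flow. Inside the layer, \eqref{inner} gives the exact rate $x^{-1}\log x$, which no fixed shift of the origin improves. Numerically $\gamma\approx1.66$, so $\lambda\gamma\approx0.55$, in agreement with the coefficient of $x^{-3/2}\log x$ in the formal expansion of $2\tau$. The proofs use no numerical values.
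\end{remark}

For a flow defined up to the leading edge, we obtain Imai's formula.

\begin{theorem}\label{drag}
Suppose that an attached flow is a smooth solution of \eqref{NS} for all $r>0$, with $\nabla\bu\in L^2$ and $\tau\in L^1$ near the origin. Then
\[
\int_0^x\tau\,dx'=2\lambda\sqrt x+\frac{\pi\beta^2}8-\lambda\gamma\,\frac{\log x}{\sqrt x}+O(x^{-1/2}).
\]
\end{theorem}

Our last result shows that the behavior in Theorem \ref{main} occurs.

\begin{theorem}\label{exist}
Attached flows exist.
\end{theorem}

\begin{remark}
The flows of Theorem \ref{exist} solve \eqref{NS} exactly outside a bounded set, as in Definition \ref{def}. We do not prove that a solution exists all the way to the sharp edge. That problem remains open, and Theorem \ref{drag} is conditional in this respect.
\end{remark}

\subsection{Main Ideas}
\emph{(a) Comparison along streamlines.} A priori the flow may vary in $x$ on any scale between $1$ and $x$, and the Reynolds stress of the perturbation may be much larger than the viscous stress. We therefore compare the flow with an approximate solution at equal values of the stream function. This extends the twisted subtraction of \cite{Se,Iy,JLY} to \eqref{NS}. The resulting vorticity difference solves a drift-diffusion equation with a source of lower order.

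\emph{(b) A nonlinear estimate at the wall.} The vorticity has no boundary condition. We test its equation with the vertical displacement of the streamlines, a nonlinear version of the quotients used in \cite{GI,GZ,IM}. The cubic terms are not small, but they combine with the quadratic terms into a positive definite form. The algebra resembles that of entropy estimates for the thin film equation \cite{DGG}.

\emph{(c) Blow-down and drift of the moment.} These estimates make the rescaled perturbations compact, and every limit solves the difference of two Prandtl equations or its linearization. The weighted $L^1$ quantity of \cite{JLY} then yields a Liouville theorem, which gives all rates below $x^{-1}$. This is accurate enough to compute the drift of the signed moment. A second blow-down, with the origin shifted by $\gamma\log L$, gives the sharp result.

\subsection{Structure of the Paper}
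Section \ref{pre} introduces the approximate solution and proves a first bound on the vorticity. Section \ref{est} contains the estimates at a fixed scale, and Section \ref{enh} the blow-down argument. Theorems \ref{main} and \ref{drag} are proved in Section \ref{pf}, and Theorem \ref{exist} in Appendix \ref{app}.\\

\textit{Notations.} The constants $c,C$, and those implicit in $\lesssim$, $\sim$ and $O(\cdot)$, may depend on the flow. They never depend on the scale $L$ or the shift $s$.

\section{Preliminary}\label{pre}
We use Kaplun's approximation \cite{Ka}, which is the Blasius solution written in parabolic coordinates:
\[
\sqrt{x+iy}=\xi+\tfrac i2\eta,\qquad\psi_a=\xi f(\eta).
\]
It satisfies the boundary conditions of \eqref{NS}.

\begin{lemma}\label{kap}
With $f$ evaluated at $\eta$, the velocity and vorticity of $\psi_a$ satisfy
\begin{gather*}
u_a=f'-\frac{\eta(\eta f'-f)}{4r},\qquad v_a=\frac{\xi(\eta f'-f)}{2r},\qquad\Omega_a=\frac{\xi f''}r,\\
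\Rs:=\bu_a\cdot\nabla\Omega_a-\Delta\Omega_a=\frac{\xi\eta f''(\eta f'-f)}{4r^3}.
\end{gather*}
\end{lemma}
\begin{proof}
We have $r=\xi^2+\eta^2/4$, $y=\xi\eta$, $\nabla\xi=(2\xi,\eta)/(4r)$ and $\nabla\eta=(-\eta,2\xi)/(2r)$. This gives the first line. Since $\xi/r$ is harmonic,
\[
4r\Rs=-\frac{2\xi}r(2f'''+ff'')'+\frac{\xi\eta}{r^2}\big(\eta f'f''+ff''+4f'''\big),
\]
and the Blasius equation gives the second.
\end{proof}

From now until the appendix, $\psi$ is a fixed attached flow.

\begin{lemma}\label{reg}
For large $r$, all derivatives of $\bu$ are bounded. If also $y\geq x/2$, then $|\Omega|+|\nabla\Omega|\lesssim e^{-cr}$.
\end{lemma}
\begin{proof}
The function $\Delta^2\psi$ is a sum of second derivatives of the bounded functions $uv$ and $u^2-v^2$. The first claim follows by bootstrapping the local $L^p$ estimates for $\Delta^2$ on unit balls, with clamped conditions on the plate and odd reflection across the negative axis. By interpolation, $\Omega\to0$ at infinity in $\{y\geq x/4\}$.

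For large $R'$, the function $e^{-(y-x/4)/10}$ is a supersolution of $\bu\cdot\nabla-\Delta$ in $\{y>0,\ y-x/4>R'\}$. By the maximum principle, a multiple of it bounds $|\Omega|$ there. Interpolation gives the bound for $\nabla\Omega$.
\end{proof}

\emph{Scaled variables.} For large $L$ and $0\leq s\leq L^{1/10}$, set $\e=L^{-1/2}$ and
\[
X=x/L,\quad Y=\e y,\quad\Psi=\e\psi,\quad\Psi_a=\e\psi_a(x-s,y),\quad\Phi=\Psi-\Psi_a.
\]
In these variables $\nabla$, $\dv$, $\Delta$ and $D^2$ are formed with $\p_1=\e\p_X$ and $\p_2=\p_Y$, and integrals are taken in $dX\,dY$. We keep the letters $\Omega=\Delta\Psi$, $\Omega_a=\Delta\Psi_a$ and $\Rs$ for the scaled quantities. Thus $[u,v]=[\p_2\Psi,-\p_1\Psi]$ and
\[
\T\Omega=\Delta\Omega,\qquad\T_a\Omega_a=\Delta\Omega_a+\Rs,\qquad\T=\Psi_Y\p_X-\Psi_X\p_Y,
\]
where $\T_a$ is defined from $\Psi_a$ in the same way. Put $U=\p_Y\Psi_a$ and $\kappa=-\p_X\Psi_a/U$. By Lemma \ref{kap} and $f=\lambda\eta^2/2+O(\eta^5)$, for $X\sim1$ and $\e Y\lesssim1$ we have
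\begin{equation}\label{coef}
\begin{gathered}
U\sim\min(Y,1),\quad|U_X|\lesssim U,\quad|\nabla U|\lesssim e^{-Y}+\e^2,\quad|U_{YY}|\lesssim U^2+\e^2,\\
|U_{XY}|+|\kappa|+|\kappa_X|+|\kappa_Y|\lesssim1,\qquad|\p_X^i\p_Y^j\Omega_a|+\e^{-2}|\Rs|\lesssim_{i,j} e^{-cY^2}.
\end{gathered}
\end{equation}

Let $Q=\{\frac14<X<4,\ 0<y<x\}$ and $Q_1=Q\cap\{1<X<2\}$. By Definition \ref{def},
\begin{equation}\label{Psi}
\min(Y^2,Y)\lesssim\Psi\lesssim Y\quad\text{in }Q,\qquad u\gtrsim_\mu1\quad\text{in }Q\cap\{\Psi\geq\mu\}.
\end{equation}
Fix a cutoff $\chi_*$ that equals one on $[0,\frac12]$ and is supported in $[0,1)$. Let $w=\chi(X)^2\chi_*(y/x)^2$, where $\chi\in C_c^\infty(\frac14,4)$ equals one on $[\frac12,3]$. A term that contains both a vorticity factor and a derivative of $\chi_*$ is $O(e^{-cL})$, even with a weight $e^{C\Psi}$. We omit such terms.

\begin{lemma}\label{tail}
Let $\T F-\Delta F=S$ in $Q$. Assume $|F|\lesssim\e^{-1}$, and $|F|+|\nabla F|\lesssim e^{-cL}$ for $y\geq x/2$. Then, for $0<\mu\leq1$ and large $L$,
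\begin{align*}
\iint_{Q_1\cap\{\Psi\geq\mu\}}e^{\sqrt2\Psi}(F^2+|\nabla F|^2)\lesssim_\mu{}&\iint_{Q\cap\{X\leq1/2\}}e^{\Psi/\sqrt X}F^2+\iint_{Q\cap\{\Psi\leq\mu\}}F^2\\
&+\iint_{Q\cap\{\Psi\geq\mu/2\}}e^{\sqrt2\Psi}S^2+\e^{10}.
\end{align*}
\end{lemma}
\begin{proof}
For $\varphi$ compactly supported in $Q$, testing with $\varphi^2F$ gives
\[
\tfrac12\iint\varphi^2|\nabla F|^2\leq\iint F^2\big(\varphi\T\varphi+2|\nabla\varphi|^2\big)+\iint\varphi^2FS.
\]
Take $\varphi=\chi_1(X)\chi_2(\Psi)\chi_*(y/x)e^h$. Here $\chi_1\in C_c^\infty(\frac14,4)$ equals one on $[\frac12,\frac72]$, $\chi_2$ rises from $0$ to $1$ on $[\mu/2,\mu]$, and
\[
h=\Psi/\sqrt2-KX-c_1\e^{-2}(X-3)_+.
\]
We have $\T\Psi=0$ and $\T X=u\gtrsim_\mu1$. Hence $\T h+4|\nabla h|^2\leq-1$ if $K$ is large and $c_1,\e$ are small. The derivatives of $\chi_1$ on $\{X\leq\frac12\}$ and those of $\chi_2$ give the first two terms on the right. On $\{X\geq\frac72\}$ we have $e^h\lesssim e^{-cL}$.
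\end{proof}

We measure the perturbation at scale $L$ by
\[
N_s(L)^2=\iint_{Q_1}e^{\Psi/\sqrt X}|\Delta\Phi|^2,\qquad
\N_s(L)=\frac1L+\sup_{L'\geq L^{1/8}}\min\Big\{1,\Big(\frac{L'}L\Big)^{5/4}\Big\}N_s(L').
\]
The first definition makes sense for all $0\leq s\leq L/2$. In that range, \eqref{coef} gives
\begin{equation}\label{shift}
|N_s(L)-N_{s'}(L)|\lesssim|s-s'|/L.
\end{equation}

\begin{lemma}\label{bdd}
For large $L$, we have $N_s(L)\lesssim1$.
\end{lemma}
\begin{proof}
The function $w-we^{-\Psi}$ vanishes on the wall together with its gradient. Therefore
\[
\iint\Omega(\T+\Delta)(we^{-\Psi})=\iint\Omega(\T+\Delta)w.
\]
On the right we integrate by parts, using $u\Omega=\frac12\p_2(u^2-v^2)-\p_1(uv)$ and $\Omega=\dv\nabla\Psi$. Each $\p_i$ on a cutoff gives a factor $\e$, and $|Q|\lesssim\e^{-1}$, so the result is $O(1)$. On the left,
\[
(\T+\Delta)(we^{-\Psi})=e^{-\Psi}\big[-w\Omega+O(\sqrt w+\e^2)\big].
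\]
Since $|\Omega|\lesssim\e^{-1}$, we get $\iint we^{-\Psi}\Omega^2\lesssim1$. The same bound holds at neighboring scales.

Let $A(L)=\iint_{Q_1}e^{\Psi/\sqrt X}\Omega^2$. Split the integral at $\Psi=M$ and apply Lemma \ref{tail} to $F=\Omega$. This gives
\[
A(L)\leq C_M+Ce^{-(\sqrt2-1)M}A(L/4).
\]
Taking $M$ large shows that $A$ is bounded. The contribution of $\Omega_a$ is bounded by \eqref{coef}.
\end{proof}

\section{Weighted Vorticity Estimates}\label{est}
Throughout this section $\delta=\N_s(L)$, so that $\e^2\leq\delta\lesssim1$.

\begin{lemma}\label{green}
In scaled variables, on the half annulus $\{L/8<r<8L\}$,
\[
\|D^2\Phi\|_{L^2}+\|\nabla\Phi\|_{L^2}+\sup_Y\|\Phi\|_{L^2_X}\lesssim\delta.
\]
\end{lemma}
\begin{proof}
Let $\phi$ be $\psi-\psi_a(\cdot-s,\cdot)$ times a radial cutoff that rises from $0$ to $1$ on $[2L^{1/8},4L^{1/8}]$. Split $\Delta\phi$ into dyadic pieces in $r$. In the original variables, the piece at $r\sim L'$ satisfies
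\[
\iint y|\Delta\phi|\,dx\,dy\lesssim(L')^{3/2}\max\{1,(L/L')^{5/4}\}\,\delta.
\]
The cutoff contributes a further $O(L^{3/8})\lesssim L^{1/2}\delta$.

Let $G$ be the Dirichlet Green function of the half-plane. For $z$ in our annulus and $|z'|\notin[L/16,16L]$, we have $|D_z^jG(z,z')|\lesssim y'L^{1-j}\max(L,|z'|)^{-2}$. Hence the potential of the distant pieces has $j$-th derivatives of size $O(\delta L^{1/2-j})$. In scaled variables this is $O(\delta\e^j)$ on a set of measure $O(\e^{-1})$, which suffices.

Let $F$ be the sum of the nearby pieces, in scaled variables, and let $P$ be its potential. Elliptic regularity and Hardy's inequality give $\|D^2P\|_{L^2}\lesssim\|F\|_{L^2}$ and $\|\nabla P\|_{L^2}\lesssim\|YF\|_{L^2}$. After a Fourier transform in $X$, the Green kernel is at most $\min(Y,Y')$. Thus $\sup_Y\|P\|_{L^2_X}\leq\int Y\|F\|_{L^2_X}dY$. All three bounds are $O(\delta)$, by \eqref{Psi} and Lemma \ref{reg}.

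Finally, $\phi$ minus the full potential is harmonic and vanishes on $y=0$. It is $o(r)$ in mean on large annuli, so it is zero.
\end{proof}

Define $Z$, the displacement $\zeta$, and the vorticity difference $\omega$ by
\[
\Psi(X,Y)=\Psi_a(X,Z),\qquad\zeta=Z-Y,\qquad\omega=\Omega(X,Y)-\Omega_a(X,Z).
\]
Both stream functions vanish exactly to second order on the wall. Hence $Z$ is smooth up to the wall, and $\zeta=0$ there. We write $Z_i=\p_iZ$.

In the rest of this section and in the next, \emph{the functions $U$, $v_a$, $\kappa$, $\Omega_a$, $\Rs$ and their partial derivatives are evaluated at $(X,Z)$} unless another argument is shown. The chain rule gives
\begin{gather}
[u,v]-[U,v_a]=U[\p_2\zeta,-\p_1\zeta],\qquad\T\zeta=U(\zeta_X+\kappa\zeta_Y),\label{id0}\\
\omega=U\Delta\zeta+U_Y(|\nabla Z|^2-1)+2\e U_XZ_1.\label{id1}
\end{gather}
Multiplying \eqref{id1} by $U$, and by $u=UZ_2$, we obtain
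\begin{align}
U\omega&=\dv(U^2\nabla\zeta)-UU_Y|\nabla\zeta|^2,\label{id2}\\
u\omega&=\dv(U^2Z_2\nabla\zeta)-\tfrac12\p_2(U^2|\nabla\zeta|^2).\label{id3}
\end{align}
Since $\T[\Omega_a(X,Z)]=Z_2\,\T_a\Omega_a$, we also have
\begin{equation}\label{eqom}
\begin{gathered}
\T\omega-\Delta\omega=S,\\
S=-\Rs+\Omega_{a,Y}\Delta\zeta+\Omega_{a,YY}(|\nabla Z|^2-1)+2\e\Omega_{a,XY}Z_1-\zeta_Y\T_a\Omega_a.
\end{gathered}
\end{equation}
Eliminating $\Delta\zeta$ by \eqref{id1},
\begin{equation}\label{S}
|S|\lesssim e^{-cZ^2}\big[\e^2+U^{-1}(|\omega|+|\nabla\zeta|+|\nabla\zeta|^2)\big].
\end{equation}

\begin{lemma}\label{zeta}
In $Q$ we have
\begin{gather}
Z\gtrsim Y,\qquad(U+\e)|\nabla Z|\lesssim1,\qquad|\omega-\Delta\Phi|\lesssim e^{-cY^2}|\zeta|,\label{pt}\\
\|\nabla\zeta\|_{L^2}+\|\zeta/Y\|_{L^2}+\sup_Y\|\zeta\|_{L^2_X}+\|e^{\Psi/(2\sqrt X)}\omega\|_{L^2}\lesssim\delta.\label{L2}
\end{gather}
Moreover, for $0<\mu\leq1$ and large $L$,
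\begin{equation}\label{int}
\iint_{Q_1\cap\{\Psi\geq\mu\}}e^{\sqrt2\Psi}(\omega^2+|\nabla\omega|^2)\lesssim_\mu\delta^2.
\end{equation}
\end{lemma}
\begin{proof}
The first bound in \eqref{pt} follows from \eqref{Psi}, and the third then follows from \eqref{coef}. For the second, note that $U\nabla Z=\nabla\Psi+\e\kappa U\,[1,0]$, and that $|\nabla\Psi|\lesssim\min(1,Y/\e)$ by Lemma \ref{reg}.

Put $\hat Y=\min(Y,1)$. We have $\Phi=\Psi_a(X,Z)-\Psi_a(X,Y)$ and
\[
U\nabla\zeta=\nabla\Phi-(\nabla\Psi_a)(X,Z)+(\nabla\Psi_a)(X,Y).
\]
Hence
\[
|\zeta|\lesssim|\Phi|/\hat Y,\qquad|\nabla\zeta|\lesssim|\nabla\Phi|/\hat Y+(e^{-cY}+\e^2)|\Phi|/\hat Y^2.
\]
Since $\Phi$ and $\nabla\Phi$ vanish on the wall, Lemma \ref{green} and Hardy's inequality give \eqref{L2}. Where $\Psi\geq\mu/2$, both $U^{-1}$ and $\nabla\zeta$ are bounded. Thus \eqref{int} follows from \eqref{S} and Lemma \ref{tail}.
\end{proof}

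The next lemma is the key estimate. It prevents $\omega$ from concentrating at the wall, and it does not require $\delta$ to be small.

\begin{lemma}\label{wall}
We have
\begin{gather}
\iint wU|D^2\zeta|^2+\int_{Y=0}w\zeta_Y^2\,dX\lesssim\delta^2,\label{w1}\\
\iint_{Q_1\cap\{Z\leq1\}}Z^{-1/2}\big(\omega^2+|\nabla\zeta|^4\big)\lesssim\delta^2.\label{w2}
\end{gather}
\end{lemma}
\begin{proof}
Let $V=\iint wU|D^2\zeta|^2$. We write $\simeq$ for equality up to $O(\delta^2+\delta V^{1/2})$.

\textit{Step 1. Transport and source.} Test \eqref{eqom} with $w\zeta$. Since $e^{-cZ^2}|\zeta|/U\lesssim\min(1,|\zeta|/Y)$, the bounds \eqref{S} and \eqref{L2} give $\iint|S\zeta|\lesssim\delta^2$. The terms with a derivative on $w$ are also $O(\delta^2)$, because $\T w$ is bounded. Therefore
\begin{equation}\label{test}
\iint w\omega\Delta\zeta+\int_{Y=0}w\omega\zeta_Y\simeq-\iint w\omega\T\zeta.
\end{equation}

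Let $B=\p_X+\kappa\p_Y$. Then $\omega\T\zeta=U\omega B\zeta$ and $\nabla B\zeta=B\nabla\zeta+\zeta_Y\nabla[\kappa(X,Z)]$. Insert \eqref{id2} and integrate by parts twice:
\begin{align*}
\iint w\omega\T\zeta={}&\iint\Big\{\tfrac12\p_X(wU^2)+\tfrac12\p_Y(w\kappa U^2)-wUU_YB\zeta\Big\}|\nabla\zeta|^2\\
&-\iint U^2\nabla\zeta\cdot\big(B\zeta\,\nabla w+w\zeta_Y\nabla[\kappa(X,Z)]\big).
\end{align*}
We have $B[U(X,Z)]=U_X+\kappa U_Y+U_YB\zeta$, so $B\zeta$ cancels in the braces. What remains there is bounded, by \eqref{pt}. In the second line, $|\nabla w|\lesssim\e$ and $\e|B\zeta|\lesssim|\nabla\zeta|$. Hence the right side of \eqref{test} is $O(\delta^2)$.

\textit{Step 2. Viscous terms.} By \eqref{id1} and $|U_X|\lesssim U$, the relation \eqref{test} becomes
\begin{equation}\label{visc}
\iint wU(\Delta\zeta)^2+\iint wU_Y(|\nabla Z|^2-1)\Delta Z+\int_{Y=0}wU_Y(Z_2-1)^2(Z_2+1)\simeq0.
\end{equation}
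For the middle term we use the identity
\begin{align*}
(|\nabla Z|^2-1)\Delta Z=2Z_1^2Z_{22}&+\p_1\big[\tfrac13Z_1^3+Z_1(Z_2^2-1)\big]\\
&+\p_2\big[\tfrac13(Z_2-1)^2(Z_2+2)-Z_1^2Z_2\big].
\end{align*}
Both brackets are $O\big(|\nabla\zeta|^2(1+|\nabla Z|)\big)$. By \eqref{coef} and \eqref{pt},
\begin{equation}\label{wUY}
|\nabla(wU_Y)|\,(1+|\nabla Z|)\lesssim\big(\e+(U^2+\e^2)|\nabla Z|\big)(1+|\nabla Z|)\lesssim1.
\end{equation}
So the brackets contribute $-\frac13\int_{Y=0}wU_Y(Z_2-1)^2(Z_2+2)+O(\delta^2)$.

Next, $\det D^2\zeta=\p_1(Z_1Z_{22})-\p_2(Z_1Z_{12})$, and $Z_1=0$ on the wall. Using \eqref{wUY} again,
\[
\iint wU\det D^2\zeta\simeq\iint wU_Y\big(-Z_1^2Z_{22}+\tfrac12Z_2\,\p_2(Z_1^2)\big)\simeq-\frac32\iint wU_YZ_1^2Z_{22}.
\]
Substituting into \eqref{visc}, we arrive at
\[
\iint wU\Big[(\Delta\zeta)^2-\frac43\det D^2\zeta\Big]+\frac13\int_{Y=0}wU_Y(Z_2-1)^2(2Z_2+1)\simeq0.
\]
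The bracket equals $|D^2\zeta|^2+\frac23\det D^2\zeta$, which is at least $\frac23|D^2\zeta|^2$. On the wall $Z_2>0$ and $U_Y\sim1$. This proves \eqref{w1}.

\textit{Step 3. The quartic term.} Let $\varphi(X,Y)$ be a fixed cutoff with bounded support in $\{w=1\}$, equal to one on $Q_1\cap\{Z\leq1\}$ and independent of $Y$ near the wall. On its support, $U\sim Z$ and $|\nabla\varphi||\nabla\zeta|\lesssim1$. Apply Young's inequality to
\[
\iint\varphi^2Z^{-1/2}|\nabla\zeta|^2\,\nabla\zeta\cdot\nabla Z=-2\iint Z^{1/2}\dv\big(\varphi^2|\nabla\zeta|^2\nabla\zeta\big).
\]
This gives
\[
\iint\varphi^2Z^{-1/2}|\nabla\zeta|^4\lesssim V+\delta^2+\iint\varphi^2Y^{-1/2}|\nabla\zeta|^2.
\]
By Hardy's inequality, the last integral is at most $C\iint Y^{3/2}|\p_Y(\varphi\nabla\zeta)|^2\lesssim\delta^2$. Together with \eqref{id1}, these bounds prove \eqref{w2}.
\end{proof}

\section{Blow-down and Enhanced Decay}\label{enh}
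Since $u>0$, we may use $(X,\Psi)$ as coordinates, with $d\Psi=u\,dY$. In these coordinates the Blasius profile is $\bar u=f'\circ f^{-1}(\Psi/\sqrt X)$.

\begin{proposition}\label{comp}
Let $L_j\to\infty$, $0\leq s_j\lesssim\log L_j$, $\delta_j\to\delta_*\in[0,\infty)$ and $L_j\delta_j\to\infty$. Assume that, for some $0<a\leq1$,
\begin{equation}\label{hyp}
\limsup_{j\to\infty}\delta_j^{-1}\N_{s_j}(TL_j)\leq C\max(1,T^{-a})\quad\text{for all }T>0.
\end{equation}
Rescale at $L_j$. Along a subsequence, $(u-U)/\delta_j\rightharpoonup\rho$ and $\omega/\delta_j\to g_\Psi$ in $L^2_{loc}(\{X,\Psi>0\})$, where $g=(\bar u+\frac12\delta_*\rho)\rho$. The limit satisfies
\begin{gather}
\rho_X=g_{\Psi\Psi},\qquad g|_{\Psi=0}=g|_{\Psi=\infty}=0,\qquad\rho g\geq\tfrac12\bar u\rho^2,\label{lim}\\
\int_T^{2T}\!\!\int_0^\infty e^{\Psi/\sqrt X}g_\Psi^2\,d\Psi\,dX\lesssim T^{1/2}\max(1,T^{-2a}).\label{limb}
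\end{gather}
If $\rho=0$, then $N_{s_j}(L_j)=o(\delta_j)$.
\end{proposition}
\begin{proof}
By \eqref{hyp}, the estimates of Section \ref{est} hold with $\delta=\delta_j$ on every compact interval of $X$.

\textit{Step 1. Compactness of the vorticity.} In the coordinates $(X,\Psi)$, with $\tilde\nabla=(\e\p_X,\p_\Psi)$,
\begin{equation}\label{vm}
\Omega=\tfrac12\p_\Psi|\bu|^2-\e v_X,\qquad\Omega_X=\tilde\nabla\cdot\big(A(\bu)\tilde\nabla\Omega\big),\qquad
A(\bu)=\frac1u\begin{pmatrix}1&-v\\-v&|\bu|^2\end{pmatrix}.
\end{equation}
The approximate flow satisfies the same relations, up to an error $O(\e^2)=o(\delta_j)$ in the second. On compact sets, therefore,
\begin{equation}\label{vmd}
\omega_X=\tilde\nabla\cdot\Big(A(\bu)\tilde\nabla\omega+\big(A(\bu)-A(\bu_a)\big)\tilde\nabla\Omega_a\Big)+o(\delta_j).
\end{equation}
By \eqref{id0}, \eqref{L2} and \eqref{int}, the functions $\omega$, $\omega_\Psi$ and the flux in \eqref{vmd} are $O(\delta_j)$ in $L^2_{loc}$.

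Localize, and take the Fourier transform with dual variables $(k_1,k_2)$. The part of $\omega/\delta_j$ with $|k_2|\geq M$ has norm $O(1/M)$. By \eqref{vmd}, the part with $|k_2|\leq M$ and $|k_1|\geq M^2$ has norm $O(1/M+\e)$. Hence $\omega/\delta_j$ is precompact in $L^2_{loc}$.

\textit{Step 2. Strong convergence of the velocity.} We claim that $v\to0$ and $u\to u_*:=\bar u+\delta_*\rho$ in $L^2_{loc}$. If $\delta_*=0$, this follows from \eqref{id0}.

In general we use the flow angle $\vartheta=\arctan(v/u)$, as Hamel and Nadirashvili \cite{HN} do for the Euler equations. In the variables $(X,Y)$,
\[
\dv(|\bu|^2\nabla\vartheta)=u\Delta v-v\Delta u=-\e\Delta\Omega.
\]
Test with $\varphi^2\vartheta$. Here $\varphi$ is a cutoff in $X$ times a cutoff in $Z$, the latter equal to one on $[2\mu,M]$ and supported in $[\mu,2M]$. On this support $\nabla\Omega$ and $\nabla\bu$ are bounded in $L^2$, so the right side tends to zero. Also $|\vartheta|\leq\pi/2$ and $|\bu|\lesssim U(1+|\nabla Z|)$. By \eqref{w2},
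\[
\limsup_j\iint\varphi^2|\bu|^2|\nabla\vartheta|^2\lesssim\frac1M+\limsup_j\iint_{Z\leq2\mu}(1+|\nabla Z|)^4\lesssim\frac1M+\sqrt\mu.
\]
Thus $\nabla\vartheta\to0$ in $L^2_{loc}$.

By \eqref{L2}, the mean of $|\bu-\bu_a|$ over $M\leq\Psi\leq2M$, for $X$ in a compact interval, is $O(M^{-1/2})$. Integrating in $\Psi$ from this strip and letting $M\to\infty$ gives $\vartheta\to0$. Consequently $v\to0$, and $\p_1v=\p_1(u\tan\vartheta)\to0$ in $L^1_{loc}$. By Step 1, $\p_\Psi(u^2/2)=\Omega+\p_1v$ converges in $L^1_{loc}$. Integrating from the same strip shows that $u$ converges in $L^1_{loc}$. Since $u$ is bounded, the claim follows.

\textit{Step 3. The limit equation.} Subtract from the first relation in \eqref{vm} its version for $\Psi_a$. Divide this difference and \eqref{vmd} by $\delta_j$. Step 2 allows us to pass to the limit. We find $\omega/\delta_j\to g_\Psi$ with $g=\frac12(u_*+\bar u)\rho$. Since $(\bar u^2/2)_{\Psi\Psi}=\bar u_X$, we also find
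\[
g_{\Psi X}=(u_*g_{\Psi\Psi}+\bar u_X\rho)_\Psi.
\]
The bound \eqref{limb} is \eqref{L2} at scale $TL_j$. Since $u-U=U\zeta_Y$ and $U^2\lesssim\min(\Psi,1)$, the function $g^2/\min(\Psi,1)$ is integrable, locally in $X$. Together with \eqref{limb}, this gives both boundary conditions.

By \eqref{int} we may integrate the equation from $\Psi=\infty$. The result is $g_X=u_*g_{\Psi\Psi}+\bar u_X\rho\in L^2_{loc}$. On the other hand, $u_*$ is locally bounded below, and the chain rule gives $g_X=u_*\rho_X+\bar u_X\rho$. This proves \eqref{lim}.

\textit{Step 4. The case $\rho=0$.} Now $\omega/\delta_j\to0$ in $L^2_{loc}$. Concentration at the wall is excluded by \eqref{w2}, and escape to $\Psi=\infty$ by \eqref{int}. Hence $\|e^{\Psi/(2\sqrt X)}\omega\|_{L^2(Q)}=o(\delta_j)$. Testing \eqref{id3} with $w\zeta$ gives
\[
\frac12\iint wU^2(1+Z_2)|\nabla\zeta|^2\lesssim\iint_Q|\omega\zeta|+\e\iint_Q|\zeta||\nabla\zeta|\leq o(\delta_j^2)+C\e^{1/2}\delta_j^2.
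\]
For $Y\leq M$, split $\zeta=\int_0^Y\zeta_Y$ at height $\mu$. This gives $\|\zeta\|_{L^2_X(1,2)}\leq C\sqrt\mu\,\delta_j+o(\delta_j)$ for each $\mu>0$. The last bound in \eqref{pt}, with \eqref{L2} for $Y\geq M$, now yields $N_{s_j}(L_j)=o(\delta_j)$.
\end{proof}

\begin{lemma}\label{liou}
Let $\rho$ be a limit in Proposition \ref{comp}. Then $\int_0^\infty\Psi\rho\,d\Psi$ is independent of $X$. Moreover $\rho=0$ in each of the following cases:
\begin{itemize}
\item[(1)] $a<1$;
\item[(2)] $a=1$, $\delta_*=0$ and $\int_0^\infty\Psi\rho\,d\Psi=0$.
\end{itemize}
\end{lemma}
\begin{proof}
Since $\rho$ and $g$ have the same sign, Kato's inequality gives $|\rho|_X\leq|g|_{\Psi\Psi}$. Test this inequality, and the equation itself, with $\Psi$. Cutoffs at $0$ and $\infty$ can be removed by \eqref{limb} and $|g|\leq\sqrt\Psi\,\|g_\Psi\|_{L^2_\Psi}$. So the signed moment is constant, and $\ell(X)=\int\Psi|\rho|\,d\Psi$ is nonincreasing.

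By \eqref{limb} and $|\rho|\leq2|g|/\bar u$, the mean of $\ell$ over $[T,2T]$ is $O(T^{1-a})$ for $T\leq1$. Letting $T\to0$ proves (1).

In case (2), $\ell(0+)$ is finite and $\rho_X=(\bar u\rho)_{\Psi\Psi}$. The functions $T\rho(TX,\sqrt T\Psi)$ solve the same linear equation. By \eqref{limb} and interior parabolic regularity, they converge to a solution $\rho^0$ along some sequence $T\to0$. The convergence holds locally smoothly and in $L^1_{loc}(dX;L^1(\Psi\,d\Psi))$. Thus $\int\Psi\rho^0\,d\Psi=0$ and $\int\Psi|\rho^0|\,d\Psi=\ell(0+)$ for almost every $X$.

The second fact forces equality in Kato's inequality, so $|\rho^0|$ is a nonnegative solution. The first fact shows that it has an interior zero. By the strong maximum principle, it vanishes at all earlier $X$. Hence $\ell(0+)=0$ and $\rho=0$.
\end{proof}

\begin{proposition}\label{rate}
For every $0<a<1$, we have $\N_0(L)\lesssim_aL^{-a}$.
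\end{proposition}
\begin{proof}
Fix a large $L_0$. By Lemma \ref{bdd},
\[
K_j=\sup_{L\geq L_0}\min(L,j)^aN_0(L)
\]
is finite. It suffices to show that this nondecreasing sequence is bounded.

Suppose not. Choose $L_j$ at which half of the supremum is reached, and put $\delta_j=N_0(L_j)$. Then $L_j\to\infty$, $L_j\delta_j\to\infty$, and $N_0(TL_j)\leq2\delta_j\max(1,T^{-a})$ whenever $TL_j\geq L_0$. So \eqref{hyp} holds with $s_j=0$. Along a subsequence, Proposition \ref{comp} and Lemma \ref{liou}(1) give $N_0(L_j)=o(\delta_j)$, a contradiction.
\end{proof}

\section{Proof of Main Results}\label{pf}
\subsection{Logarithmic Drift of the Moment}
In the original variables, let $\Xi=\int_0^y\bar\psi\,dy'=xf_1(t)$ and
\[
M[\phi](x)=\int_0^x\Xi\,(\bar u_{yy}\phi-\bar u\Delta\phi)\,dy.
\]
Fix $\chi_0\in C_c^\infty(1,2)$ with integral one, and set
\[
m_s(L)=\int\chi_0(X)\,M[\psi-\psi_a(\cdot-s,\cdot)](LX)\,dX.
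\]

\begin{lemma}\label{moment}
For $0\leq s\leq L^{1/10}$, we have $m_s(L)=\frac12(\gamma\log L-s)+O(1)$.
\end{lemma}
\begin{proof}
First let $s=0$ and $\delta=L^{-7/8}$, so that $\N_0(L)\lesssim\delta$. We work in the variables $(X,Y)$, and evaluate all coefficients at $(X,Y)$. The perturbation solves
\[
(\T_a-\Delta)\Delta\Phi+\Phi_Y\Omega_{a,X}-\Phi_X\Omega_{a,Y}=-\Rs-(\Phi_Y\p_X-\Phi_X\p_Y)\Delta\Phi.
\]
Test with $\chi_1(X)\chi_*(y/x)\Xi$, where $\chi_1\in C_c^\infty(1,4)$. There are no wall terms, since $\Xi=O(Y^3)$. After integration by parts, the quadratic term is $O(\delta^2/\e)$ by Lemma \ref{green}. Replacing $\Psi_a$ by the Blasius stream function, and dropping $\p_1^2$ on the test function, costs $O(\e^2\delta)$. By Lemma \ref{kap} and \eqref{gamma}, $\int\Rs\,\Xi\,dY=\e^2\gamma/(2X)+O(\e^4)$. We obtain
\begin{equation}\label{mom}
\frac1L\int\chi_1'\,M[\psi-\psi_a]\,dX-\iint\chi_1\chi_*(k\Delta\Phi-\tilde k\Phi)=-\frac{\gamma}{2L}\int\frac{\chi_1}X\,dX+O(\delta^2/\e),
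\end{equation}
where
\[
k=\bar u\,\Xi_X-\bar\psi_X\bar\psi+\bar u=f'f_1-\tfrac12f^2+f',\qquad
\tilde k=\bar u_{YY}\Xi_X-\bar u_{XY}\bar\psi=\frac{f_1f'''+\frac12ff''}X.
\]
As a function of $t$, $k$ has derivative $(1+f_1)f''$. Hence $k_{YY}=\tilde k$, and $k$ tends to a constant $k_\infty$ at a Gaussian rate. Since $\Phi=\Phi_Y=0$ on the wall, the second integral in \eqref{mom} equals
\[
k_\infty\iint\Phi\,\Delta(\chi_1\chi_*)+O(\e^2\delta)=O(\e\delta).
\]

For $1\leq\theta\leq2$, choose $\chi_1'=\chi_0-\theta^{-1}\chi_0(\cdot/\theta)$. Then $\int\chi_1/X\,dX=\log\theta$, and \eqref{mom} gives
\[
m_0(\theta L)-m_0(L)=\tfrac\gamma2\log\theta+O(L^{-1/4}).
\]
Summing over dyadic scales proves the lemma for $s=0$.

Finally, the Prandtl equation gives
\[
\int_0^\infty\Xi\,(\bar u_{yy}\bar\psi_x-\bar u\bar\psi_{xyy})\,dy=-\int_0^\infty\Xi\,\bar u_{yyy}\,dy=-\frac12.
\]
By Taylor's formula, $M[\psi_a-\psi_a(\cdot-s,\cdot)]=-s/2+O((1+s^2)/x)$. This proves the general case.
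\end{proof}

\subsection{Sharp Decay of the Vorticity}
\begin{proposition}\label{sharp}
With $s(L)=\gamma\log L$, we have $\N_{s(L)}(L)\lesssim L^{-1}$.
\end{proposition}
\begin{proof}
By \eqref{shift}, it suffices to bound $b(L)=LN_{s(L)}(L)$. Proposition \ref{rate} gives $b(L)\lesssim L^{1/4}$, so
\[
K_j=\sup_{L\geq L_0}b(L)\min\{1,(j/L)^{1/2}\}
\]
is finite. Suppose that $K_j\to\infty$. Choose $L_j$ at which half of the supremum is reached, and put $s_j=s(L_j)$ and $\delta_j=N_{s_j}(L_j)$. Then $L_j\to\infty$, $\delta_j\to0$ and $L_j\delta_j\to\infty$. By \eqref{shift}, for $TL_j\geq L_j^{1/9}$,
\[
N_{s_j}(TL_j)\leq2\delta_j\max(T^{-1},T^{-1/2})+\frac{C|\log T|}{TL_j}.
\]
Thus \eqref{hyp} holds with $a=1$. Let $\rho$ be the limit from Proposition \ref{comp}.

We now identify its moment. With coefficients evaluated at $(X,Y)$, Taylor's formula gives $\Delta\Phi=\omega+\Omega_{a,Y}\zeta+O(e^{-cY^2}\zeta^2)$ and $\Phi=U\zeta+O(\zeta^2)$. By \eqref{L2},
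\[
\frac{m_{s_j}(L_j)}{L_j}=-\iint\chi_0\,\Xi\,\bar u\,\omega\,dY\,dX+o(\delta_j).
\]
Replacing $\bar u\,dY$ by $d\Psi$, and $Y$ by $Z$ in $\Xi$, costs another $o(\delta_j)$. For the Blasius flow, $\p_\Psi\Xi=\Psi/\bar u$. Therefore
\[
\frac{m_{s_j}(L_j)}{L_j\delta_j}\to-\iint\chi_0\,\Xi\,(\bar u\rho)_\Psi\,d\Psi\,dX=\int_0^\infty\Psi\rho\,d\Psi.
\]
The left side tends to zero by Lemma \ref{moment}. Lemma \ref{liou}(2) gives $\rho=0$. Then $N_{s_j}(L_j)=o(\delta_j)$, a contradiction.
\end{proof}

\subsection{Sharp Convergence Rates (Theorem \ref{main})}
Let $\phi=\psi-\psi_a$ and $a<1$. In the original variables, on $\{r\sim L\}$, Lemma \ref{green} and Proposition \ref{rate} give
\[
\|D^2\phi\|_{L^2}+L^{-1/2}\|\nabla\phi\|_{L^2}\lesssim L^{1/4-a}.
\]
By the Gagliardo--Nirenberg inequality, $\|\nabla\phi\|_{L^p}\lesssim L^{1/4-a+1/p}$ for $2\leq p<\infty$. All derivatives of $\nabla\phi$ are bounded, by Lemma \ref{reg}. Interpolation on unit balls therefore yields
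\begin{equation}\label{ptw}
|\nabla\phi|+|D^2\phi|\lesssim_\sigma r^{-3/4+\sigma}.
\end{equation}
By Lemma \ref{kap}, $u_a-\bar u=-\beta\eta/(4r)+O(1/x)$, uniformly in $y$. Since $\eta^2=2(r-x)$, the maximum of $\eta/r$ at fixed $x$ is $(2x)^{-1/2}$. This proves \eqref{outer}.

Now take $s=s(L)$ and $L\leq x\leq2L$. Then
\[
u_a(x-s,y)=\bar u+\frac{\gamma\log x}{2x}\,tf''(t)+O\Big(\frac{1+t}x\Big).
\]
The remaining part of $u$ is $\Phi_Y$, and $\sup_Y\Phi_Y^2\leq2\|\Phi_Y\|_{L^2_Y}\|\Phi_{YY}\|_{L^2_Y}$. Lemma \ref{green} and Proposition \ref{sharp} give the bound on $E_1$.

On the wall, $\tau=\lambda(x-s)^{-1/2}(1+\zeta_Y)^2$, and $\zeta_Y$ is bounded by \eqref{ptw}. The bound on $E_2$ follows from \eqref{w1} and Proposition \ref{sharp}.\qed

\subsection{The Drag (Theorem \ref{drag})}
Let $W=\chi_*(r/L)$. In the original variables, test the vorticity equations of $\psi$ and $\psi_a$ with $yW$. This is justified by cutting off at $r\sim\mu$, since the resulting error is at most $C\iint_{r\leq\mu}|\Omega|(|\bu|+\mu^{-1})$, which tends to zero with $\mu$. Using $v\Omega=\frac12\p_x(u^2-v^2)+\p_y(uv)$, we get
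\[
\int_0^\infty\tau W\,dx=\iint\Big\{\tfrac12(u^2-v^2)W_x+uvW_y-y\Omega\,\bu\cdot\nabla W-\Omega\Delta(yW)\Big\}.
\]
The same identity holds for $\psi_a$, with $\tau_a=\lambda/\sqrt x$ and the additional term $-\iint yW\Rs$. The expression in braces is supported where $r\sim L$. By Lemma \ref{green}, its integrals for $\psi$ and $\psi_a$ differ by $O(L^{3/4}\N_0(L))$, which tends to zero.

By \eqref{inner}, $\tau-\tau_a$ is integrable at infinity. Since $dx\,dy=2r\,d\xi\,d\eta$ and $\int_0^\infty\xi^2r^{-2}d\xi=\pi/(2\eta)$, we conclude that
\[
\int_0^\infty(\tau-\tau_a)\,dx=\iint y\Rs\,dx\,dy=\frac\pi4\int_0^\infty\eta f''(\eta f'-f)\,d\eta=\frac{\pi\beta^2}8.
\]
Summing \eqref{inner} over dyadic intervals gives $\int_x^\infty(\tau-\tau_a)=\lambda\gamma x^{-1/2}\log x+O(x^{-1/2})$. Subtracting the two formulas finishes the proof.\qed

\appendix
\section{Appendix: Proof of Theorem \ref{exist}}\label{app}
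We show that the linearization at $\psi_a$ is onto, up to compactly supported forces. We work in the original variables. Fix a large $R$, and let $\mathcal D=\{y>0,\ r>R\}$ and $A_L=\mathcal D\cap\{L<r<2L\}$.

Let $\mathcal X$ consist of the functions $\phi\in H^2_{loc}(\overline{\mathcal D})$ that vanish on $\p\mathcal D$, have zero gradient on the plate and on $r=R$, and satisfy
\[
L^{5/8}\big\|\big(e^{\eta/2}\Delta\phi,\ D^2\phi,\ L^{-1/2}\nabla\phi\big)\big\|_{L^2(A_L)}\to0\quad\text{as }L\to\infty.
\]
Let $\mathcal Y$ consist of the distributions $F_0+\dv F$ with
\[
L^{5/8}\big\|e^{\eta/2}\big(LF_0,\ L^{1/2}F\big)\big\|_{L^2(A_L)}\to0\quad\text{as }L\to\infty.
\]
The norms are the suprema over $L\geq R$, with an infimum over representations for $\mathcal Y$. Note that $C_c^\infty(\mathcal D)$ is dense in $\mathcal Y$.

Here we write $U=u_a(x,y)$, so that $U=f'(\eta)(1+O(r^{-1/2}))$. Put $\zeta=\phi/U$ and $\omega=\Delta\phi-\Omega_{a,y}\zeta$. For $\Lambda\geq0$ define
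\[
\Lin_\Lambda\phi=(\bu_a\cdot\nabla-\Delta)\Delta\phi+\phi_y\Omega_{a,x}-\phi_x\Omega_{a,y}+\frac\Lambda rU\omega.
\]
The linear versions of \eqref{id2} and \eqref{eqom} are
\begin{equation}\label{lin}
U\omega=\dv(U^2\nabla\zeta),\qquad\Lin_\Lambda\phi=\Big(\bu_a\cdot\nabla-\Delta+\frac\Lambda rU\Big)\omega-S_1,
\end{equation}
where
\[
S_1=\Omega_{a,y}\Delta\zeta+2\nabla\Omega_{a,y}\cdot\nabla\zeta-\zeta_y\,\bu_a\cdot\nabla\Omega_a-\Rs_y\zeta.
\]
Equations are understood weakly, with the natural condition $\Delta\phi=0$ on the negative axis. Let $\mathcal X_1=\{\phi\in\mathcal X:\Lin_0\phi\in\mathcal Y\}$, with the graph norm. Its elements are locally $H^3$ up to $y=0$ for $r>R$. The term $U\omega/r$ is bounded from $\mathcal X$ to $\mathcal Y$.

\begin{lemma}\label{semi}
For every $\Lambda\geq0$, the operator $\Lin_\Lambda:\mathcal X_1\to\mathcal Y$ has closed range and finite dimensional kernel.
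\end{lemma}
\begin{proof}
It suffices to show that $\|\phi\|_{\mathcal X}\lesssim\|\Lin_\Lambda\phi\|_{\mathcal Y}+\|\phi\|_{L^2(r\leq R')}$ for some $R'$. Otherwise there are $\phi_j$ with $\|\phi_j\|_{\mathcal X}=1$, $\Lin_\Lambda\phi_j\to0$ in $\mathcal Y$, and $\phi_j\to0$ in $L^2_{loc}$. Testing with a cutoff times $\phi_j$ gives $\phi_j\to0$ in $H^2_{loc}(\overline{\mathcal D})$.

The proof of Lemma \ref{green} bounds the norm of $\mathcal X$ by its first component and a local $H^2$ norm. Hence the first component stays bounded below at some scales $L_j\to\infty$. Rescale at $L_j$ and put $\delta_j=L_j^{-7/8}$. The bounds of Lemma \ref{green} and \eqref{L2} hold at every scale $TL_j$, with $\delta=\delta_jT^{-7/8}$ and with $e^\eta$ in place of $e^{\Psi/\sqrt X}$. The scaled data $F_0,F$ are $o(\delta_j)$ in $L^2(e^\eta)$.

We check the other two estimates used in Proposition \ref{comp}. First, test \eqref{lin} with $w\zeta$. The data contribute $\iint(F_0w\zeta-F\cdot\nabla(w\zeta))=o(\delta_j^2)$, and the damping contributes $O(\delta_j^2)$. The remaining terms are the quadratic part of the computation in Lemma \ref{wall}. This gives \eqref{w1}, and Hardy's inequality then gives $\iint_{Q_1\cap\{Y\leq1\}}Y^{-1/2}\omega^2\lesssim\delta_j^2$.

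Second, test with $\varphi^2e^\eta\omega$, where $\varphi$ localizes to $r\sim L_j$ and $\eta\geq\mu$. In the original variables $\bu_a\cdot\nabla\eta=-f(\eta)/(2r)$ and $|\nabla\eta|^2=1/r$. We obtain
\[
\iint\varphi^2e^\eta\big(|\nabla\omega|^2+\eta\,\omega^2\big)\lesssim_\mu\delta_j^2.
\]
This replaces \eqref{int}, with the factor $\eta$ preventing escape to infinity.

Steps 1, 3 and 4 of Proposition \ref{comp} now apply with $\delta_*=0$. Step 2 is not needed, as the coefficients are those of $\psi_a$. The limit solves $\rho_X+\Lambda\rho/X=(\bar u\rho)_{\Psi\Psi}$ and obeys \eqref{limb} with $a=7/8$. The damping only decreases $\int\Psi|\rho|\,d\Psi$, so the proof of Lemma \ref{liou}(1) gives $\rho=0$. The first component of the norm at scale $L_j$ therefore tends to zero, a contradiction.
\end{proof}

\begin{lemma}\label{onto}
For large $\Lambda$, the operator $\Lin_\Lambda$ is onto.
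\end{lemma}
\begin{proof}
By Lemma \ref{semi}, it suffices to solve $\Lin_\Lambda\phi=F_0$ for $F_0\in C_c^\infty(\mathcal D)$. Let $W=r^{5/4}$. Consider smooth functions $\zeta,\vartheta$ with compact support in $\{y\geq0,\ r>R\}$ that vanish on $y=0$. The weak form of $-\iint W\vartheta\,\Lin_\Lambda(U\zeta)$ is
\[
\mathfrak a(\zeta,\vartheta)=\iint\omega\Big(\bu_a\cdot\nabla+\Delta-\frac\Lambda rU\Big)(W\vartheta)+\iint S_1W\vartheta+2\int_{y=0}WU_y\zeta_y\vartheta_y.
\]
Note that $U_y=0$ on the negative axis. Set
\[
V=\iint WU|D^2\zeta|^2+\int_{y=0}WU_y\zeta_y^2,\qquad H=\iint r^{1/4}|\nabla\zeta|^2,\qquad H_U=\iint r^{1/4}U^2|\nabla\zeta|^2.
\]
Hardy's inequality gives $\iint r^{1/4}\zeta^2/y^2\lesssim H$, and $H\leq\mu V+C_\mu H_U$ for every $\mu>0$.

We estimate $\mathfrak a(\zeta,\zeta)$ by integrating by parts as in Lemma \ref{wall}. Since $\omega=U\Delta\zeta+2\nabla U\cdot\nabla\zeta$ and $|\nabla U|^2+|D^2U|\lesssim1/r$, the viscous and boundary terms give $V+O(H+\sqrt{VH})$. The term with $S_1$ is $O(H+\sqrt{VH})$. The transport term is $\iint\dv(U^2\nabla\zeta)(\p_x+\kappa\p_y)(W\zeta)$, where now $\kappa=v_a/U$. It is $O(H)$, because $|\nabla\kappa|+|U_x+\kappa U_y|\lesssim1/r$.

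The damping term equals $\Lambda\big(H_U+\frac14\iint r^{-3/4}U^2\zeta\zeta_r\big)$. On each half circle, $U$ increases with the polar angle $\theta$ up to a factor $1+O(R^{-1/2})$, and $\zeta=0$ at $\theta=\pi$. Hence $\|U\zeta\|_{L^2_\theta}\leq(2+O(R^{-1/2}))\|U\zeta_\theta\|_{L^2_\theta}$, and the damping term is at least $\Lambda H_U/3$. For large $\Lambda$ we conclude that $\mathfrak a(\zeta,\zeta)\gtrsim V+H$.

We now use Lions's lemma \cite{Li}. It states that a bilinear form which is coercive on a subspace of a Hilbert space, and continuous in its first argument for each second argument in that subspace, represents every bounded functional on the subspace. Applied in the completion under $V+H$, it gives a weak solution $\phi=U\zeta$ with the required boundary values and
\[
\iint r^{5/4}\big(|D^2\phi|^2+r^{-1}|\nabla\phi|^2+\omega^2\big)<\infty.
\]
Finally, test \eqref{lin} with $\varphi^2We^{\min(\eta,K)}\omega$, where $\varphi$ cuts off to $\eta\geq1$ and $r\geq2R$. We have $\bu_a\cdot\nabla\eta\leq0$, the damping absorbs the other derivatives of the weight, and $S_1$ has Gaussian coefficients. Letting $K\to\infty$ gives $\iint r^{5/4}e^\eta\omega^2<\infty$. Hence $\phi\in\mathcal X$.
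\end{proof}

\begin{proof}[Proof of Theorem \ref{exist}]
The index is constant along a norm continuous path of semi-Fredholm operators \cite[Chapter IV]{Kt}. By Lemmas \ref{semi} and \ref{onto}, $\Lin_0$ is therefore Fredholm. By density, its range has a finite dimensional complement $E\subset C_c^\infty(\mathcal D)$. So there is a bounded operator $\mathcal S:\mathcal Y\to\mathcal X_1$ with $\Lin_0\mathcal Sh-h\in E$ for all $h\in\mathcal Y$.

For $\phi\in\mathcal X_1$, the Gagliardo--Nirenberg inequality and local $H^3$ estimates on unit balls give $|\nabla\phi|\lesssim r^{-9/16}\|\phi\|_{\mathcal X_1}$ for $r\geq2R$. Put $\chi_K=1-\chi_*(r/K)$. It follows that
\[
\mathcal B(\phi,\tilde\phi)=\dv\big(\chi_{4R}\,[\phi_y,-\phi_x]\,\Delta\tilde\phi\big)
\]
is bounded from $\mathcal X_1\times\mathcal X_1$ to $\mathcal Y$. By Lemma \ref{kap}, $\|\chi_K\Rs\|_{\mathcal Y}\lesssim K^{-1/8}$. For large $K$, the contraction principle solves
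\[
\phi=-\mathcal S\big(\chi_K\Rs+\mathcal B(\phi,\phi)\big).
\]
Then $\psi=\psi_a+\phi$ solves \eqref{NS} outside a bounded set and satisfies condition (1) of Definition \ref{def}. As in Lemma \ref{reg}, it is smooth there, with bounded derivatives of the velocity. Interpolation gives $|D^2\phi|\lesssim r^{-9/16}$. Thus $|\phi_y|\lesssim x^{-9/16}\min(y,1)=o(\bar u)$ for $y\leq x$, and condition (2) holds as well.
\end{proof}

\end{document}
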